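\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{constr}{Construction}
\theoremstyle{plain}
\newtheorem{teo}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{conj}[definition]{Conjecture}

\newcommand{\Net}{\mathcal N}
\DeclareMathOperator{\dist}{dist}

\title{Edge colorings and circular flows on cubic expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jaeger and Swart conjectured that a bridgeless cubic graph is
$3$-edge-colorable if its girth is large, or if its cyclic edge-connectivity is
large. Kochol disproved the first statement, and the second one is open. We
prove that large girth is sufficient for expanders. For every $\varepsilon>0$
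there is an integer $g$ such that a cubic graph is $3$-edge-colorable whenever
its girth is at least $g$ and all its eigenvalues but the first have absolute
value at most $3-\varepsilon$. The circular flow number of such a graph is
exactly $4$. In particular, all cubic Ramanujan graphs whose girth exceeds an
absolute constant are $3$-edge-colorable.
\end{abstract}

\section{Introduction}

All graphs are finite and loopless. An $r$-regular graph is \emph{class $1$} if
its edges can be properly colored with $r$ colors, and \emph{class $2$}
otherwise. Thus a cubic graph is class $1$ exactly when it has a $2$-factor
whose circuits are all even. For a real number $r\ge2$, a nowhere-zero $r$-flow
is a circulation with values in $[1,r-1]$ on some orientation of the graph. The
circular flow number $\phi_c(G)$ of a bridgeless graph $G$ is the least $r$ for
which such a flow exists. On cubic graphs this number detects edge colorings.

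\begin{teo}[\cite{Steffen,Tutte}]\label{teo:Tutte}
Let $G$ be a bridgeless cubic graph. Then $\phi_c(G)=3$ if $G$ is bipartite,
$\phi_c(G)=4$ if $G$ is class $1$ and not bipartite, and $\phi_c(G)>4$ if $G$ is
class $2$.
\end{teo}

Mattiolo and Steffen \cite{MS} studied this relation in higher degrees. They
proved that the circular flow numbers of $(2t+1)$-regular class $2$ graphs have
infimum $2+\frac{2}{2t-1}$, and their extremal graphs are built from cubic class
$2$ graphs. They also found $(2t+1)$-regular class $1$ graphs with
$\phi_c>2+\frac2t$. In the other direction, Jafari \cite{Jafari} recently proved
that $(4p+2)$-edge-connected graphs satisfy $\phi_c<2+\frac1p$. For cubic graphs
a basic question remains: which conditions of girth and connectivity force
$\phi_c\le4$?

\begin{conj}[\cite{JS}]\label{conj:girth}
Every bridgeless cubic graph of girth at least $7$ is class $1$.
\end{conj}

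\begin{conj}[\cite{JS}]\label{conj:cyclic}
Every cyclically $7$-edge-connected cubic graph is class $1$.
\end{conj}

Kochol \cite{Kochol} showed that Conjecture \ref{conj:girth} fails with any
constant in place of $7$. His graphs have small cyclic edge-cuts, and to our
knowledge Conjecture \ref{conj:cyclic} is open with any larger constant. Random
cubic graphs are class $1$ with high probability, because they are hamiltonian
\cite{RW}. The proof is a moment computation, which gives no criterion for an
individual graph.

Let $G$ be $d$-regular with adjacency eigenvalues
$d=\lambda_1\ge\dots\ge\lambda_n$, and put
$\lambda(G)=\max\{|\lambda_2|,|\lambda_n|\}$. Ferber and Jain \cite{FJ} proved
that a simple graph $G$ of even order is class $1$ if
$\lambda(G)\le d^{1-\varepsilon}$ and $d$ is large. By \cite{DMMPS}, $G$ is
hamiltonian if $d/\lambda(G)$ exceeds a large constant. Neither result applies to
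cubic graphs. Our main theorem states that in degree $3$ an arbitrarily small
spectral gap is enough, provided that the girth is a large constant.

\begin{teo}\label{teo:main}
For every $\varepsilon>0$ there is an integer $g$ such that every cubic graph $G$
of girth at least $g$ with $\lambda(G)\le3-\varepsilon$ is class $1$.
\end{teo}

These graphs are not bipartite, so $\phi_c(G)=4$ by Theorem \ref{teo:Tutte}.
Cubic Ramanujan graphs are bipartite or satisfy $\lambda(G)\le2\sqrt2$, and they
exist with arbitrarily large girth \cite{Morgenstern}. We obtain the following.

\begin{cor}
If $G_1,G_2,\dots$ are cubic class $2$ graphs whose girths tend to infinity, then
$\lambda(G_i)\to3$. In particular, cubic Ramanujan graphs of class $2$ have
bounded girth.
\end{cor}

Theorem \ref{teo:main} establishes Conjectures \ref{conj:girth} and
\ref{conj:cyclic} for expanders, with a constant that depends on the gap. It does
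not settle Conjecture \ref{conj:cyclic} in general, and our proof needs the gap at
both ends of the spectrum.

In Section \ref{sec:paths} we show how to cover a cubic graph of large girth by
paths whose ends lie in a prescribed sparse set. In Section \ref{sec:main} we
embed in $G$ a sparse subgraph which completes every such cover of the remaining
vertices to an even $2$-factor. This is an instance of the absorption method
\cite{RRS}, and the use of a robustly matchable bipartite graph in it follows
Montgomery \cite{Montgomery}. We also borrow halving along paths \cite{Gabow}, the
choice of disjoint paths by random walks and the Local Lemma \cite{BFU}, and the
application of the Local Lemma to connected sets in order to keep expansion
\cite{FM}.

Throughout, the girth is chosen after all other parameters. Hence every connected
subgraph whose size is bounded in terms of these parameters is a tree, and its
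paths are the unique shortest paths between their ends.

\section{Path covers with prescribed ends}\label{sec:paths}

We use the Lov\'asz Local Lemma in the following form.

\begin{lem}[Local Lemma]\label{lem:LLL}
Consider finitely many events, where each event $A$ is determined by a nonempty
set $v(A)$ out of a family of independent random variables. Let $0<\gamma\le1$. If
\[
\sum_{A\colon \xi\in v(A)}\Pr(A)\,e^{\gamma|v(A)|}\le\frac\gamma2
\]
for every variable $\xi$, then with positive probability none of the events
occurs.
\end{lem}

This is \cite[Lemma 5.1.1]{AS} with $x_A=\Pr(A)e^{\gamma|v(A)|}$, since
$1-x\ge e^{-2x}$ for $0\le x\le\frac12$.

In this section a graph may have \emph{semi-edges}, that is, edges with only one
end. They count in degrees, and a path may begin or end with one. Let $R$ be a
cubic graph in which some ordinary edges are declared \emph{fixed}. All other
edges, including the semi-edges, are \emph{free}. A vertex is \emph{special} if it
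is incident with a fixed edge or a semi-edge, and \emph{plain} if it is incident
with no fixed edge. An \emph{$N$-weighting} is a map $y\colon E(R)\to\{0,\dots,N\}$
that equals $N$ on the fixed edges and has sum $2N$ at every vertex. An edge $e$ is
\emph{odd} if $y(e)$ is odd. Every vertex meets zero or two odd edges, so the odd
edges form circuits and paths between semi-edges.

\begin{definition}
The graph $R$ is an \emph{$\ell$-frame} if the following hold.
\begin{itemize}
\item[F1.] Every vertex meets at most one edge that is fixed or a semi-edge, and
every path of free edges between two special vertices has length at least $3$.
\item[F2.] Every plain vertex is joined to the end of a semi-edge by a path of
length at most $\ell$ whose vertices are all plain.
\item[F3.] There is a $32$-weighting $y$ with $0<y(e)<32$ for every free edge $e$.
\end{itemize}
\end{definition}

\begin{teo}\label{teo:paths}
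Let $R$ be an $\ell$-frame whose girth is sufficiently large in terms of $\ell$.
Then $R$ has disjoint paths, each beginning and ending with a semi-edge, that
together contain all vertices and all fixed edges.
\end{teo}

We will halve the weighting in F3 five times, while keeping the following property.
A \emph{request} for an $N$-weighting $y$ is a triple $(e,v,\sigma)$, where $e$ is a
free edge, $v$ is an end of $e$, $\sigma=\pm1$ and $0\le y(e)+\sigma\le N$. A
\emph{continuation} of this request is a path $e=e_0,e_1,\dots,e_j$ of free edges,
with $j\ge1$ and with $v$ between $e_0$ and $e_1$, such that
\[
0\le y(e_i)+(-1)^i\sigma\le N\qquad\text{for all } i.
\]
It is an \emph{escape} if $e_j$ is a semi-edge. We call $y$ \emph{$h$-flexible} if
every request has an escape with at most $h$ edges. From now on $R$ is an
$\ell$-frame.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(i)] If $v$ is a plain end of an edge $e$, then there is a path with at most
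$2\ell+3$ edges that starts with $e$, passes through $v$, has only plain vertices
from $v$ on, and ends with a semi-edge different from $e$.
\item[(ii)] Every request $(e,v,\sigma)$ has a continuation with two edges. It has
two of them if $\sigma=1$ and $v$ is plain.
\end{itemize}
\end{lem}

\begin{proof}
(i) By F1 a plain vertex has at most one neighbor that is not plain. So we can walk
away from $e$ through plain vertices until we find a semi-edge or have made
$\ell+1$ steps. In the latter case apply F2 to the last vertex. The path obtained
does not reach $v$, and the union of the two paths contains the required one.

(ii) If $\sigma=1$, the other two edges at $v$ have total weight at least $N+1$. So
both have positive weight, and at most one is fixed. If $\sigma=-1$, their total
weight is at most $2N-1$. So one of them has weight less than $N$, and it is free.
\end{proof}

\begin{lem}\label{lem:stable}
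Let $y$ and $y'$ be $N$-weightings, where $y$ is $h$-flexible, and let $m\ge1$.
Suppose that within distance $4m+h$ of any vertex they differ on at most $m$ edges.
Then $y'$ is $(4m+h)$-flexible.
\end{lem}

\begin{proof}
Continue a request for $y'$ by $4m$ edges in all possible ways. We may assume that
no semi-edge is reached. Among four consecutive vertices of a continuation, two are
entered with sign $+1$, and by F1 one of these is plain. By Lemma
\ref{lem:basic}(ii) there are at least $2^m>m$ continuations. If $y$ and $y'$ agree
on the last edge of a continuation, extend it by an escape for $y$ that starts with
this edge. The last edges together with their extensions are pairwise edge-disjoint.
Hence $y$ and $y'$ agree on one of them, which gives an escape for $y'$.
\end{proof}

\begin{lem}\label{lem:switch}
For every $h$ there is $m=m(h,\ell)$ with the following property. Let $y$ be an
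$h$-flexible $N$-weighting, where $N=1$ or $N$ is even, and let $v$ be a plain end
of an odd edge $e$. Then there are a tree $S$ with at most $m$ edges, which consists
of $e$ and of edges beyond $v$, and an $N$-weighting $y'$ that differs from $y$ only
on $S-e$, such that $S$ contains a path of $y'$-odd edges from $e$ through $v$ to a
semi-edge.
\end{lem}

\begin{proof}
Let $e=e_0,e_1,\dots,e_j$ be given by Lemma \ref{lem:basic}(i). We make these edges
odd one after the other. Suppose that $e_0,\dots,e_{i-1}$ are odd and $e_i$ is even.
Then the third edge $f$ at the common vertex $u$ of $e_{i-1}$ and $e_i$ is odd. Both
$e_i$ and $f$ are free. There is a sign $\sigma$ such that $\sigma$ can be added to
the weight of $e_i$ and $-\sigma$ to the weight of $f$. Indeed, for $N=1$ take
$\sigma=1$, and for even $N$ the weight of $f$ can be changed in both directions.

Make these two changes, and continue them with alternating signs along two escapes
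that lead away from $u$. No escape is needed for a semi-edge. We get an
$N$-weighting in which $e_0,\dots,e_i$ are odd. If the previous weighting was
$h'$-flexible, then at most $2h'$ edges were changed, and the new one is
$9h'$-flexible by Lemma \ref{lem:stable}. There are at most $2\ell+2$ steps. Let $S$
be the union of $e_0,\dots,e_j$ and all escapes used.
\end{proof}

We call $y'-y$ a \emph{switch} at the directed edge $(e,v)$, and $S$ its
\emph{support}.

\begin{lem}\label{lem:short}
For every $h$ there are $h'$ and $\Lambda$, depending only on $h$ and $\ell$, with
the following property. If $R$ has an $h$-flexible $N$-weighting, where $N=1$ or $N$
is even, then it has an $h'$-flexible $N$-weighting whose odd edges form only paths,
each with fewer than $\Lambda$ edges.
\end{lem}

\begin{proof}
Let $y$ be the given weighting, let $m$ be as in Lemma \ref{lem:switch}, and let $L$
be large. Traverse each path and circuit of odd edges in both directions. For each
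direction divide it into blocks of $L$ consecutive directed edges, with fewer than
$L$ edges left over. Any $3L$ consecutive edges contain a block. By F1, at least
$L/4$ edges of a block point to a plain vertex. Choose one of them uniformly at
random in each block. For a given block, the expected number of other chosen edges
within distance $20(m+h)$ of its own is $O(1/L)$. By Lemma \ref{lem:LLL} with
$\gamma=1$, we can choose so that all these distances exceed $20(m+h)$.

Fix a switch at each chosen edge. Activate the switches independently with
probability $\frac12$, and add the active ones to $y$. The result $y'$ is always an
$N$-weighting, and by Lemma \ref{lem:stable} it is $(4m+h)$-flexible.

Fix a directed edge. Let $E_t$ be the event that it is the first edge of a $y'$-odd
path with $t$ edges, and put $L'=2m+3L+1$. We claim that
\begin{equation}\label{eq:decay}
\Pr(E_{t+L'})\le(1-2^{-L'})\Pr(E_t)\qquad(1\le t\le\Lambda).
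\end{equation}
The path $P$ that witnesses $E_t$ is unique, and the event that $P$ is odd depends
only on the switches whose supports share an edge with $P$. Condition on $P$ and on
the states of these switches. The remaining switches are still independent. Suppose
for the moment that they are all inactive, and follow the odd edges for $m+3L$
further steps.

If we reach a semi-edge, then with probability at least $2^{-m-3L}$ the remaining
switches that we met are indeed inactive, and $E_{t+L'}$ fails. Otherwise, the last
$3L$ edges avoid the supports of the switches on which we conditioned, because
supports are trees with at most $m$ edges. These $3L$ edges are therefore $y$-odd,
and one of them, say $e$, is a chosen edge with our direction. With probability at
least $2^{-m-3L}$ the switch at $e$ is active and the remaining switches met before
$e$ are inactive. Then the odd path reaches $e$ and ends within $m$ more steps. This
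proves \eqref{eq:decay}.

For each path with $\Lambda$ edges consider the event that it is $y'$-odd. This
event depends on at most $\Lambda$ switches, and it is impossible if it depends on
none. An edge lies on at most $\Lambda$ odd paths with $\Lambda$ edges, and if it
lies on one, then it starts an odd path with at least $\Lambda/2$ edges. By
\eqref{eq:decay}, the events that involve a given switch have total probability at
most
\[
2m\Lambda\,(1-2^{-L'})^{\Lambda/(2L')-2}.
\]
For large $\Lambda$, Lemma \ref{lem:LLL} applies with $\gamma=1/\Lambda$. The
resulting weighting has no circuit of odd edges, since the girth exceeds $\Lambda$.
\end{proof}

\begin{lem}\label{lem:halve}
Let $N$ be even, and let $y$ be an $h$-flexible $N$-weighting whose odd edges form
only paths with fewer than $\Lambda$ edges. Then $R$ has an $(h+2\Lambda)$-flexible
$\frac N2$-weighting.
\end{lem}

\begin{proof}
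The odd edges are free. Add $+1$ and $-1$ alternately along each odd path, and call
the result $z$. Then $z/2$ is an $\frac N2$-weighting. Let $(e,v,\sigma)$ be a
request for $z/2$.

Suppose first that $y(e)$ is even. Then this is also a request for $y$; let
$e_0,e_1,\dots$ be its escape. As long as its edges are even, they form a
continuation for $z/2$. If $e_i$ is the first odd edge, then the common vertex of
$e_{i-1}$ and $e_i$ meets an odd edge $f$ with $z(f)-y(f)=-(-1)^i\sigma$. We have
\[
z(f)+2(-1)^i\sigma=y(f)+(-1)^i\sigma\in[0,N],
\]
and the same holds with alternating signs along the rest of the odd path through
$f$. Following this path gives an escape with at most $h+\Lambda$ edges.

If $y(e)$ is odd, continue the request by Lemma \ref{lem:basic}(ii). Within
$\Lambda$ steps we reach a semi-edge, or a $y$-even edge to which the first case
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:paths}]
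For the weighting in F3, every path of free edges is a continuation. So it is
$(2\ell+4)$-flexible by F1 and Lemma \ref{lem:basic}(i). Apply Lemmas
\ref{lem:short} and \ref{lem:halve} for $N=32,16,8,4,2$, and then Lemma
\ref{lem:short} for $N=1$. The edges of weight $1$ form the required paths.
\end{proof}

\section{Cubic expanders of large girth are class $1$}\label{sec:main}

Let $G$ be a cubic graph of order $n$ with $\lambda(G)\le3-\varepsilon$. A
\emph{dart} is an edge with a direction. The \emph{walk of length $t$ from a dart
$d$} is the random non-backtracking walk with $t$ darts, the first of which is $d$.
The \emph{branch} of a dart $uv$ consists of the vertices, at distance less than
half the girth from $u$, whose shortest path from $u$ starts with $uv$. Rapid mixing
of these walks is well known \cite{ABLS}. We prove the version we need in the
appendix.

\begin{lem}\label{lem:mix}
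There is $\theta=\theta(\varepsilon)\in(0,1)$ such that for all nonempty sets $S,D$
of darts and all $t\ge2$, the walk of length $t$ from a uniformly chosen dart of $S$
ends with a dart of $D$ with probability at most
$\frac{|D|}{3n}+\theta^{t-2}\sqrt{|D|/|S|}$.
\end{lem}

Fix an even integer $\kappa\ge20$ with $2^{3-\kappa/2}\le\varepsilon/20$, and a
multiple $k\ge1000$ of $4$ with $\theta^k\le2^{-50}$. Let $w$ be a large integer and
put $T=kw$. Asymptotic notation refers to $w\to\infty$. Implied constants and the
letter $C$ depend only on $\varepsilon$. The girth of $G$ is large in terms of $w$.

We first define a tree $Q$ whose vertices have signs.

\begin{constr}
\begin{itemize}
\item[i.] A \emph{hub of sign $\sigma$} is obtained from a complete binary tree with
between $T^3$ and $2T^3$ leaves by subdividing every edge once. We use the same tree
for all hubs. The original vertices get sign $\sigma$ and the subdividing vertices
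get sign $-\sigma$. A \emph{collector} is obtained from a complete binary tree with
between $T^5$ and $2T^5$ leaves by replacing every edge with a path of length
$\kappa$. Its signs alternate, and the original vertices are positive.
\item[ii.] Take three \emph{optional} hubs with signs $-,+,-$ and roots $a,b^+,b^-$,
respectively. Add a positive vertex $p$, a negative vertex $q$, and the edges $pq$,
$pa$, $qb^+$, $qb^-$.
\item[iii.] Take five \emph{ordinary} hubs of each sign and one collector. Connect
their eleven roots to distinct subdividing vertices of the hub of $a$ by
\emph{joining paths} of length $1$ or $2$, along which the signs alternate.
\end{itemize}
\end{constr}

The tree $Q$ has radius $O(\log T)$, and $qb^-$ is its only edge whose ends have the
same sign. A vertex of degree $i$ in $Q$ has $3-i$ \emph{slots}, which stand for its
missing edges. The slot at $p$ is the \emph{port}. Distinguish one slot at every
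leaf. In each hub and in the collector, call $T^2$ of the distinguished slots
\emph{sources}. The other distinguished slots of the ordinary hubs and of the
collector are \emph{targets}. There are four \emph{classes} of slots: the targets of
the positive hubs, those of the negative hubs, those of the collector, and the port.

We place copies of $Q$ in $G$, together with an identification of their slots with
the edges leaving them. These copies are called \emph{sites}, and the copy of $p$ in
a site is its \emph{center}.

\begin{lem}\label{lem:sites}
There are a number $\eta\ge2^{-41w}$ and a family of sites, with centers at pairwise
distance greater than $20w$, such that the following hold for every dart $d$.
\begin{itemize}
\item[(a)] For each $x\in V(Q)$, the walk of length $T/2$ from $d$ ends at a copy of
$x$ with probability at most $1.01\eta$.
\item[(b)] For each slot of $Q$ and $t\in\{T,T+1\}$, with probability at least
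$0.99\eta/3$ the last dart of the walk of length $t$ from $d$ enters a site through
this slot, and no other center is within distance $7w$ of its last $T/2$ darts.
\end{itemize}
\end{lem}

\begin{proof}
Mark the vertices independently with probability $2^{-40w}$. A marked vertex is a
center if no other vertex within distance $20w$ is marked. The probability $\eta$ of
this event is the same for all vertices, and $\eta\ge2^{-41w}$. At every vertex choose
independently a uniformly random embedding of $Q$ and its slots that maps $p$ to this
vertex. Keep the embeddings at the centers.

By symmetry, a vertex is a copy of $x$ with probability $\eta$, and a dart enters a
site through a given slot with probability $\eta/3$. Given the latter event, another
marked vertex lies within distance $7w$ of a given walk with probability
$O(T2^{7w-40w})$. So the probabilities in (a) and (b), as functions of our choices,
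have expectations $\eta$ and $(1-o(1))\eta/3$.

Group the walks by their first $T/4$ darts. The contribution of a group depends only
on choices within distance $27w$ of vertices at depth at least $T/2-1$ on its walks,
and these sets are disjoint for different groups. Each probability is thus an average
of $2^{T/4-1}$ independent variables with values in $[0,1]$. By Hoeffding's
inequality it deviates from its expectation by more than $\eta/1000$ with probability
at most $2\exp(-2^{T/4}\eta^2/10^6)\le\exp(-2^{T/8})$. Each of these events depends on
the choices at no more than $2^{2T}$ vertices, and each vertex affects at most
$2^{2T}$ events. Apply Lemma \ref{lem:LLL} with $\gamma=2^{-2T}$.
\end{proof}

Fix such sites, and let $s$ be their number. By averaging, (a) holds for all lengths
at least $T/2$, and $s\le1.01\eta n$. Since the centers are far apart,
\begin{equation}\label{eq:sparse}
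\text{at most $3\cdot2^{\max\{j-10w,\,0\}}$ centers have distance $j$ from a given vertex.}
\end{equation}

Let $\rho\in\{3w,5w,7w\}$ and $t\in\{T,T+1\}$. A \emph{$\rho$-route} of length $t$
from a dart $d$ to a class is a path of length $t$ that starts with $d$ and ends by
entering a site through a slot of this class, such that no other center in the branch
of $d$ is within distance $\rho$ of the path. We call $d$ \emph{$\rho$-clear} if no
center in its branch is within distance $\rho+w$ of its tail.

\begin{lem}\label{lem:routes}
If $d$ is $\rho$-clear and the class has $c$ slots in $Q$, then the walk of length
$t$ from $d$ is a $\rho$-route to this class with probability at least $0.98c\eta/3$.
\end{lem}

\begin{proof}
The walk comes within distance $\rho$ of a center at distance $j$ from its start with
probability at most $2^{\rho+1-j}$. By \eqref{eq:sparse}, its first $t-T/2+1$ darts
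come within distance $\rho$ of a center in the branch of $d$ with probability at most
\[
\sum_{\rho+w<j\le T}6\cdot2^{\rho-\min\{j,10w\}}\le6T2^{-w}.
\]
Given these darts, it ends in the class with probability at most $1.01c\eta$, by Lemma
\ref{lem:sites}(a). Subtract the product of these bounds from the bound in Lemma
\ref{lem:sites}(b).
\end{proof}

\subsection*{Construction of $\Net$}

We define three random objects at a dart $d$. Every route below is chosen uniformly
among the routes with the stated data.
\begin{itemize}
\item \emph{Corridors.} Extend each of the four paths of length $3$ that start with
$d$ by a $3w$-route of length $T$ from its last dart to a port. The four resulting
paths are called corridors.
\item \emph{Leg.} Take a $5w$-route from $d$ to the targets of the collectors. Its
length is $T$ if the tail of $d$ is positive and $T+1$ otherwise. Grow corridors at
the third dart of each inner vertex.
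\item \emph{Wire.} Take a $7w$-route of length $T+1$ from $d$ to the targets of the
hubs whose sign is opposite to that of the tail of $d$. Grow a leg at the third dart
of each inner vertex.
\end{itemize}
The lengths allow us to give alternating signs to the vertices of legs and wires, in
agreement with the signs of their ends.

In every site, grow a wire at each source of a hub and a leg at each other slot of a
hub. Grow a leg at each source of the collector; these legs are called \emph{links}.
Grow corridors at all remaining slots except the port. Everything grown from one slot
is a \emph{tentacle}. It is a tree with $O(T^3)$ vertices, and different tentacles
are chosen independently.

Every $\rho$-route above starts with a $\rho$-clear dart. For routes grown from a site
this holds because the centers are far apart. For the others it holds because they
are grown from a $(\rho+2w)$-route. So Lemma \ref{lem:routes} always applies.

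\begin{lem}\label{lem:tentacles}
The tentacles can be chosen so that the following hold.
\begin{itemize}
\item[(i)] No two routes end at the same target.
\item[(ii)] If two vertices on different tentacles both have distance at least $w$
from all centers, then they have distance at least $\kappa$ from each other.
\item[(iii)] For every set $X$ of hubs of the same sign, the wires grown from $X$ end
in at least $\min\{2|X|,3s\}$ hubs. For every set $X$ of collectors, the links grown
from $X$ end in at least $\min\{2|X|,0.6s\}$ collectors.
\end{itemize}
\end{lem}

\begin{proof}
For $\mu\colon V(G)\to[0,\infty)$ put
\[
A_j\mu(v)=2^{-j}\sum_{u\colon\dist(u,v)=j}\mu(u),\qquad
\|\mu\|=\max_v A_{T/2}\,\mu(v).
\]
The operators $A_j$ that occur are polynomials in the adjacency matrix, so they
commute, and $\|A_j\mu\|\le\frac32\|\mu\|$. For $j\ge T/2$ we have
$A_j\mu\le A_{j-T/2}A_{T/2}\,\mu\le\frac32\|\mu\|$. If $\mu$ is the indicator of the
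copies of one vertex of $Q$, then $\|\mu\|\le2\eta$ by Lemma \ref{lem:sites}(a).

Consider all routes to one class, which has $c$ slots, and let $\chi$ be the
indicator of the vertices carrying these slots. Let $\mu(v)$ and $\mu^*(v)$ be the
expected numbers of these routes that start at $v$ and that contain $v$. By Lemma
\ref{lem:routes}, a route of length $t$ from $u$ contains a vertex $v$ at distance $j$
from $u$ with probability at most $C2^{-j}A_{t-j}\chi(v)/(c\eta)$. For $j\le T/2$ this
is at most $C2^{-j}$. Summing over $u$, and treating $j\le T/2$ and $j>T/2$
separately, we get
\begin{equation}\label{eq:load}
\mu^*\le C\sum_{j\le T/2}A_j\mu+\frac{C\|\mu\|}{c\eta}\sum_{j\le T/2}A_j\chi,
\qquad\text{and so}\qquad \|\mu^*\|\le CT\|\mu\|.
\end{equation}
In the same way, the expected number of routes that end at a given slot is at most
$C\|\mu\|/(c\eta)$.

We apply Lemma \ref{lem:LLL} with $\gamma=0.1$ and the tentacles as variables. For (i)
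and (ii) there is one bad event for each pair of tentacles. Two routes of the same
tentacle cannot end in the same site, because of the girth.

(i) For wires, $\|\mu\|=O(T^2\eta)$ and $c\ge T^3$, so a target receives $O(1/T)$
wires in expectation. Legs start on wires or at $O(T^3)$ slots of each site. So for
legs $\|\mu\|=O(T^3\eta)$ by \eqref{eq:load}, and a target receives $O(1/T^2)$ legs in
expectation. A tentacle has at most one wire and at most $T$ legs. Hence the bad
events that involve a given tentacle have total probability $O(1/T)$.

(ii) The routes of corridors start at distance $2$ from a leg or a site. Thus
$\|\mu\|\le T^C\eta$ for all classes. Sorting the vertices $u$ by the point where the
path from $v$ to $u$ leaves the path from $v$ to $x$, we find
\[
2^{-j}\sum_{u\colon\dist(u,v)=j}2^{-\dist(u,x)}\le3(j+1)\,2^{-\dist(v,x)}
\]
whenever $j$ and $\dist(v,x)$ are at most $3T$. Apply \eqref{eq:load} to wires, legs
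and corridors in turn. It follows that the expected number of routes through $v$ is
at most $T^C\sum_x2^{-\dist(v,x)}$, where $x$ runs over the vertices of sites within
distance $2T$ of $v$. Suppose that $v$ has distance at least $w-2$ from all centers.
Since $Q$ has radius $O(\log T)$, this bound is at most $T^C2^{-w}$ by
\eqref{eq:sparse}. Every vertex of a tentacle is within distance $2$ of one of its
routes, and $O(T^3)$ vertices are within distance $\kappa+2$ of a tentacle. So the bad
events that involve a given tentacle have total probability $o(1)$.

(iii) Let $m=5s$ in the case of hubs and $m=s$ in the case of collectors. Form a
bipartite graph between the possible origins and the $m$ possible destinations, in
which two of them are adjacent if their distance is at most $T+1$. Its degrees are at
most $2^{2T}$. If (iii) fails, then by passing to a component we find a nonempty set
$X$ of origins and a set $Y$ of destinations such that $X\cup Y$ is connected,
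$|Y|<\min\{2|X|,0.6m\}$, and all $T^2|X|$ routes from the sources of $X$ end in $Y$.
These are the bad events.

The number of targets in $Y$ is at most $0.6cs\le0.606c\eta n$, and also at most
$4T^5|X|$. By Lemmas \ref{lem:mix} and \ref{lem:routes}, the probability that a route
ends in $Y$, averaged over the sources of $X$, is at most
\[
\frac{0.606c\eta/3+T^C\theta^{T-2}}{0.98c\eta/3}\le\frac23,
\]
because $\theta^T\le2^{-50w}$. By the inequality of arithmetic and geometric means,
the event has probability at most $(2/3)^{T^2|X|}$. A given origin lies in at most
$2^{10Tj}$ connected sets of size at most $3j$. So these events contribute at most
$\sum_{j\ge1}2^{10Tj}(2e^{0.1}/3)^{T^2j}=o(1)$ to the sum in Lemma \ref{lem:LLL}.
\end{proof}

Fix such tentacles. If a wire ends at a target, discard the tentacle grown from this
target. After that, if a remaining leg ends at a target, discard the corridors grown
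from this target. No wire or link is discarded. Let $\Net$ be the union of the sites,
the wires and the remaining legs. All vertices of hubs and wires have degree $3$ in
$\Net$, and every dart that leaves $\Net$ is a port or starts four remaining corridors.

\begin{lem}\label{lem:convex}
The wires and legs of $\Net$ are internally disjoint from each other and from the
sites. Let $P$ be empty or a remaining corridor. Then only the ends of $P$ lie in
$\Net$, and every path of length less than $\kappa$ from $\Net$ to $\Net\cup P$ lies
in $\Net\cup P$.
\end{lem}

\begin{proof}
Call a site \emph{attached} to a tentacle if the tentacle starts there or one of its
routes ends there. A tentacle and its attached sites form a tree of bounded size.
Every center within distance $3w$ of a tentacle belongs to an attached site. Indeed,
if it lies in the branch of a route that comes this close, then the route ends in its
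site. Otherwise it is also this close to the route or site from which that route was
grown, and we repeat the argument. Hence the statement holds for two vertices in
sites, for a vertex in a site and one on a tentacle, and for two vertices on the same
tentacle.

It remains to exclude vertices $u\in V(\Net)$ and $u'$ on different remaining
tentacles which are equal or are joined by a path of length less than $\kappa$, where
$u$, $u'$ and this path avoid all sites. By Lemma \ref{lem:tentacles}(ii), both are
within distance $2w$ of one center. Its site is attached to both tentacles, and the
shortest paths from $u$ and $u'$ to the site enter it through the same slot. So the
edge of this slot belongs to both tentacles. It is not a port, since $u$ lies on a
wire or leg and corridors are longer than $2w$. By Lemma \ref{lem:tentacles}(i), one
tentacle starts at this slot and the other ends there. But then the first one was
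discarded.
\end{proof}

\subsection*{Construction of the absorbing set $U$}

Let $\Net'$ be the union of the collectors and links. By Lemma
\ref{lem:tentacles}(iii) each of its components contains at least $0.6s$ collectors,
so $\Net'$ is connected. Let $F_0$ be the set of edges of the joining paths and of the
legs of $\Net$ other than links.

The vertices of odd degree in $\Net$ outside $\Net'$ are the vertices of hubs, the
copies of $q$, and the inner vertices of wires. Every site has $13$ hubs, each of odd
order, and every wire has $T$ inner vertices. So their number is even, and an even
number of edges of $F_0$ have an end in $\Net'$. Since $\Net'$ is connected, there is
a set $J\subseteq E(\Net')$ such that every vertex of $\Net'$ has degree $0$ or $2$ in
$F_0\cup J$. Let $U$ be obtained from $V(\Net)$ by deleting the vertices of $\Net'$
that have degree $0$. The neighbor of a center through its port is called a \emph{port
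vertex}.

\begin{lem}\label{lem:absorb}
If $V(G)\setminus U$ can be partitioned into paths, each of which joins two distinct
port vertices, then $G$ is class $1$.
\end{lem}

\begin{proof}
Give each site one of three states, which selects edges at $p$ and $q$ as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
state & signs of $p,q$ & selected edges & roots of active optional hubs\\ \hline
$0$ & $+,-$ & $pa,\ pq,\ qb^+$ & $a,\ b^+$\\
$+$ & $+,-$ & port, $pq,\ qb^+$ & $b^+$\\
$-$ & $-,+$ & port, $pq,\ qb^-$ & $b^-$
\end{tabular}
\end{center}
All ordinary hubs are active. Suppose that the states $+$ and $-$ occur equally often.
Then the active hubs and the wires between them form a bipartite graph $B$ whose two
sides have the same size, which is at most $6s$.

The graph $B$ has a perfect matching. Otherwise, by Hall's theorem, a set $X$ on one
side has a neighborhood $Y$ with $|Y|<|X|$. Lemma \ref{lem:tentacles}(iii) gives
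$|Y|\ge3s$. The complement of $Y$ in its side also has fewer neighbors than elements,
so it has more than $3s$ elements. This is impossible.

We turn a perfect matching of $B$ into a matching $M$ of $G$. On a wire used by it,
take the perfect matching of the wire, which covers both ends. On every other wire,
take the perfect matching of the inner vertices. A hub of sign $\sigma$ has a perfect
matching after the deletion of any vertex $x$ of sign $\sigma$: match every
subdividing vertex with its neighbor farther from $x$. Use this with $x$ the leaf that
is already covered if the hub is active, and with $x$ the root if it is not.

Let $F$ consist of $F_0\cup J$, the selected edges, and all edges of hubs and wires
that are not in $M$. Every vertex of $U$ has degree $2$ in $F$. Apart from the
selected ports, all edges of $F$ join vertices of $U$ with opposite signs. Giving all
sites state $0$, we see that $|U|$ is even.

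As $n$ is even, an even number of the given paths have odd order. Give alternating
signs to the vertices of each path, so that half of the paths of odd order have
positive ends. A site gets state $+$ if its port vertex is a negative end, state $-$
if it is a positive end, and state $0$ otherwise. The states $+$ and $-$ occur equally
often. The corresponding set $F$ and the given paths form a $2$-factor of $G$ in which
every edge joins opposite signs. All its circuits are even.
\end{proof}

Consider a path with both ends in $U$ which has at least one inner vertex and no inner
vertex in $U$. Its length is at least $\kappa$. Otherwise it lies in $\Net$ by Lemma
\ref{lem:convex}. Then its ends are vertices of collectors that have degree $3$ in
$\Net$, but such vertices are at distance at least $\kappa$ from each other.

Hence every vertex of $G-U$ has at most one neighbor in $U$, and those that have one
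are at pairwise distance at least $\kappa-2$ in $G-U$. Let $R$ be obtained from $G-U$
by adding a semi-edge at each port vertex and suppressing the other vertices of degree
$2$. The edges created by suppression are fixed.

\begin{lem}\label{lem:frame}
The graph $R$ is a $3T$-frame.
\end{lem}

\begin{proof}
A path of free edges between special vertices has length at least $\kappa-4$, and F1
follows.

We prove F2. The plain vertices are the port vertices, their neighbors in $R$, and the
vertices at distance at least $3$ from $U$. Let $v$ be of the last kind. If
$\dist(v,\Net)\le2$, we first move to a vertex at distance $3$ from $\Net$. If $v$ has
degree $3$ in $\Net$, then it has distance at least $\kappa$ from $U$, and four steps
suffice. Otherwise we move directly away from $\Net$, which by Lemma \ref{lem:convex}
keeps the distance from $U$ at least $3$.

So assume that $\dist(v,\Net)\ge3$. By Lemma \ref{lem:sites}(b), a shortest path from
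$v$ to $\Net$ has length at most $T$. If it ends with a port, we are done. Otherwise
its last three edges, reversed, are the beginning of a remaining corridor. We follow
the path up to these three edges, and then the corridor up to its port vertex. By Lemma
\ref{lem:convex} all vertices on the way are plain.

We prove F3. Let $E^\circ$ be the set of free edges that are not semi-edges, and let
$Z$ be the set of ends of fixed edges. We look for
$\varphi\colon E^\circ\to[-\frac14,\frac14]$ with sum $\frac13$ at each vertex of $Z$
and sum $0$ at all other vertices. By linear programming duality, $\varphi$ exists if
for every $f\colon V(R)\to\mathbb R$
\begin{equation}\label{eq:dual}
\frac13\sum_{z\in Z}|f(z)|\le\frac14S,\qquad\text{where }
S=\sum_{uv\in E^\circ}|f(u)+f(v)|.
\end{equation}
Let $S'$ be the sum of $|f|$ over the special vertices, and extend $f$ by zero to
$V(G)$. If $f$ takes values in $\{0,\pm1\}$, then
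\[
2(S+S')=2\sum_{uv\in E(G)}|f(u)+f(v)|\ge\sum_{uv\in E(G)}(f(u)+f(v))^2
\ge\varepsilon\sum_v|f(v)|,
\]
because $\lambda_n\ge-3+\varepsilon$. Apply this to
$\operatorname{sign}(f)\mathbf 1_{|f|>x}$ and integrate over $x>0$. We get
$2(S+S')\ge\varepsilon\sum_v|f(v)|$ for all real $f$.

In $(V(R),E^\circ)$ the balls of radius $j=\kappa/2-3$ around the special vertices are
disjoint complete binary trees. For a path from the root $z$ to a leaf $z'$, the value
$|f(z)|$ is at most $|f(z')|$ plus the sum of $|f(u)+f(v)|$ over the edges $uv$ of the
path. Averaging over the leaves and summing over $z$ gives
\[
S'\le\frac S2+2^{-j}\sum_v|f(v)|\le\frac S2+\frac{S+S'}{10}.
\]
Thus $S'\le\frac23S$, which proves \eqref{eq:dual}.

Put $y=1$ on fixed edges, $y=\frac23$ on semi-edges and $y=\frac23-\varphi$ on
$E^\circ$. Then $16y$ has sum $32$ at every vertex and lies in $[1,15]$ on free edges.
Lift $16y$ to the bipartite double cover of $R$. Its incidence matrix is totally
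unimodular, so the values can be rounded up or down to integers without changing the
sums at the vertices. Adding the two values over each edge of $R$ gives the required
$32$-weighting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
The number $T$ depends only on $\varepsilon$, and the girth of $R$ is at least half the
girth of $G$. By Lemma \ref{lem:frame}, Theorem \ref{teo:paths} applies to $R$. Its
paths contain all fixed edges. After we restore the suppressed vertices and remove the
semi-edges, they partition $V(G)\setminus U$ into paths between distinct port vertices.
By Lemma \ref{lem:absorb}, $G$ is class $1$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:mix}]
Consider real functions on the darts with the Euclidean norm $|\cdot|$. Let $\Pi$ be
the orthogonal projection that averages over the three darts with a common tail, let
$\iota$ reverse darts, and put $K=\Pi-\frac12(I-\Pi)$. The transition operator of the
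walk is $W=\iota K$. All these operators preserve the constant functions and their
orthogonal complement, and
\[
|Kf|^2=\tfrac14|f|^2+\tfrac34|\Pi f|^2 .
\]
On functions that depend only on the tail, $\Pi\iota\Pi$ acts as one third of the
adjacency matrix of $G$.

Let $|f|=1$, with $f$ orthogonal to the constants. If $|f-\Pi f|\ge\varepsilon/3$,
then $|W^2f|^2\le|Kf|^2\le1-\varepsilon^2/12$. Otherwise
\[
|\Pi Wf|\le|\Pi\iota\Pi f|+\tfrac12|f-\Pi f|\le1-\frac\varepsilon3+\frac\varepsilon6,
\]
and so $|W^2f|^2=|KWf|^2\le\frac14+\frac34(1-\varepsilon/6)^2$. Hence there is
$\theta=\theta(\varepsilon)\in(0,1)$ with $|W^2f|\le\theta^2$ for all such $f$. As $W$
has norm at most $1$, we get $|W^{t-1}f|\le\theta^{t-2}$. The probability in the
statement is $\langle\mathbf 1_S,W^{t-1}\mathbf 1_D\rangle/|S|$. The bound follows by
writing $\mathbf 1_D$ as the constant $|D|/(3n)$ plus a function orthogonal to the
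constants.
\end{proof}

\end{document}
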